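\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\HH}{\mathsf{HH}}
\newcommand{\QH}{\mathsf{QH}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Homological mirror symmetry for Hilbert schemes of K3 surfaces}
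\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homological mirror symmetry for compact hyperk\"ahler manifolds of $\mathrm{K3}^{[n]}$ type, for every $n$ and every polarization of divisibility one. The Fukaya category is taken with a canonical background class, and the mirror is the Hilbert scheme of $n$ points on a mirror K3 surface. This follows from a McKay correspondence on the symplectic side: if the Fukaya category of a K3 surface is non-degenerate, then its $n$th symmetric power is the Fukaya category of the $n$th Hilbert scheme. We show that Nakajima's correspondences satisfy a Heisenberg relation in Floer theory, and conclude by automatic split-generation. As in the work of Perutz and Sheridan, the results are deduced from a stated list of general properties of Fukaya categories.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

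\subsection{Standing assumptions}
\label{subsec:setup}

We work over the algebraically closed Novikov field
\[ \Lambda := \Big\{ \sum_{j\ge 0} c_j q^{\lambda_j} : c_j\in\C,\ \lambda_j\in\R,\ \lambda_j\to+\infty \Big\}. \]
Its valuation ring is $\Lambda_0$, with maximal ideal $\Lambda_+$.

Let $S$ be a complex K3 surface, not necessarily algebraic, with a holomorphic symplectic form $\Omega$. We regard $S$ as a real symplectic manifold by means of $\omega:=\re\Omega$. By Yau's theorem and hyperk\"ahler rotation, every K3 surface with a K\"ahler form is symplectomorphic to one of these.

Let $X_n:=S^{[n]}$ be the Hilbert scheme (Douady space) of $n$ points, with the induced holomorphic symplectic form $\Omega_n$ \cite{Beauville}. We give it the symplectic form $\omega_n:=\re\Omega_n$. This is a K\"ahler form for a rotated complex structure on $X_n$. Put $\delta_n:=-c_1(\cO^{[n]})$, where $\cO^{[n]}$ is the tautological bundle of rank $n$. Then $\delta_0=\delta_1=0$, and for $n\ge2$ we have
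\[ H^2(X_n;\Z)=H^2(S;\Z)\oplus\Z\delta_n, \qquad [\omega_n]=([\omega],0). \]

\subsection{The Fukaya category}

The Fukaya category $\F(X)$ of a closed symplectic manifold depends on a \emph{background class} $b_X\in H^2(X;\Z/2)$, which governs orientations: a brane $L$ must satisfy $w_2(L)=b_X|_L$. We always take
\[ b_{X_n}:=\delta_n \bmod 2. \]
In particular the background class of $S$ is zero. For $n\ge2$, the class $b_{X_n}$ is the only non-zero element in the radical of the Beauville--Bogomolov form modulo $2$. It is therefore canonically defined on every manifold of $\mathrm{K3}^{[n]}$ type, that is, on every K\"ahler deformation of $X_n$.

We write $\D(X)$ for the split-closed triangulated envelope of $\F(X)$. Following Perutz and Sheridan \cite{PS}, we do not fix one construction of $\F(X)$. Section \ref{sec:fuk} lists the properties that we use and indicates where they come from. \emph{All our theorems assume these properties.} None of them refers to Hilbert schemes or to hyperk\"ahler geometry.

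\subsection{Split-generating the Fukaya category}

One calls $\F(X)$ \emph{non-degenerate} if the open-closed map hits the unit of $\QH^\bullet(X)$. Perutz and Sheridan \cite{PS} showed that if the derived category of a maximally unipotent Calabi--Yau variety embeds in $\D(X)$, then it is all of $\D(X)$, and $\F(X)$ is non-degenerate. Ganatra \cite{Ganatra} and Sanda \cite{Sanda} extended this to any non-zero homologically smooth subcategory.

These results reduce homological mirror symmetry to the construction of an embedding. Such embeddings have been constructed for tori \cite{AS}, for K3 surfaces \cite{Seidel,SS,HK} and for Calabi--Yau hypersurfaces \cite{Sheridan,GHHPS}; see also \cite{BH} for toric degenerations. The constructions rest on a torus fibration, or on a computation in the complement of an ample divisor. We know of no earlier case of the conjecture for an irreducible hyperk\"ahler manifold of complex dimension greater than two.

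\subsection{Homological mirror symmetry}

\begin{defn}
A symplectic manifold $X$, with its background class, is \emph{homologically mirror} to a smooth projective variety $Y$ over $\Lambda$ if $\D(X)$ is quasi-equivalent to the dg enhancement of $D^bCoh(Y)$.
\end{defn}

We use the following theorem as a black box, after extending scalars to $\Lambda$. For the quartic it is due to Seidel \cite{Seidel}.

\begin{thm}[Hacking--Keating \cite{HK}]
\label{thm:hk}
A K3 surface with a K\"ahler form in a primitive integral class of square $2d$ is homologically mirror to a projective K3 surface $Y_d$ of Picard rank $19$, defined over $\C(\!(q)\!)$.
\end{thm}

\subsection{Main theorems}

For a $\Lambda$-linear $A_\infty$ category $\cC$, let $\Sym^n\cC$ be the split-closed triangulated envelope of the crossed product $\cC^{\otimes n}\rtimes\fS_n$.

\begin{main}
\label{main:sym}
Suppose that $\F(S)$ is non-degenerate. Then $\F(X_n)$ is non-degenerate for every $n\ge1$, and there is a quasi-equivalence
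\[ \Sym^n\D(S)\simeq\D(X_n). \]
In particular, if $S$ is homologically mirror to a K3 surface $Y$, then $S^{[n]}$ is homologically mirror to $Y^{[n]}$.
\end{main}

Recall that a class $H\in H^2(X;\Z)$ has \emph{divisibility one} if its Beauville--Bogomolov pairing with some integral class equals $1$.

\begin{main}
\label{main:hms}
Let $X$ be a projective manifold of $\mathrm{K3}^{[n]}$ type, $n\ge2$. Let $H$ be an ample class of divisibility one and Beauville--Bogomolov square $2d$. Equip $X$ with any K\"ahler form in the class $H$, and with its canonical background class. Then $X$ is homologically mirror to $Y_d^{[n]}$.
\end{main}

The proofs are in \S\ref{subsec:pf}. Here is the idea. The nested Hilbert scheme is a holomorphic Lagrangian correspondence from $S\times X_{n-1}$ to $X_n$, so it is Lagrangian for the real symplectic forms. It induces a functor $Q_n$, and composing these functors gives
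\[ \Phi_n\colon\D(S)^{\otimes n}\to\D(X_n). \]
The main point is a Heisenberg relation, Theorem \ref{thm:heis}, which computes the Floer cohomology between objects in the image of $Q_n$. It implies that the monad of $\Phi_n$ is the sum of the permutation functors. This embeds a twisted form of $\Sym^n\D(S)$ in $\D(X_n)$. Automatic split-generation shows that the embedding is an equivalence, and the second Betti number of $X_n$ shows that the twist is trivial.

The geometric composition of these correspondences is singular, and we never form it. Instead we construct the comparison map from the unit class of a certain smooth space of squares of ideals. Generic Lagrangians see only configurations of distinct points, and on them this map is an isomorphism to leading order in $q$.

\subsection{Relation to earlier work}

The correspondences, and their Heisenberg relations in cohomology, are due to Nakajima \cite{Nakajima} and Grojnowski \cite{Grojnowski}. Categorical versions for coherent sheaves and for symmetric quotients appear in \cite{CL,Krug}. The space of squares of ideals, and its smoothness, are due to Negu\c{t} \cite{Negut}, who used it to prove commutation relations for coherent sheaves. The argument that holomorphic Lagrangians are unobstructed is that of Solomon and Verbitsky \cite{SV}. Abouzaid and Smith \cite{AS} used Lagrangian correspondences to prove mirror symmetry for a product, and Mak and Smith \cite{MS} studied Fukaya--Seidel categories of Hilbert schemes of Milnor fibres.

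Theorem \ref{main:sym} is a symplectic counterpart of the theorem of Bridgeland--King--Reid and Haiman \cite{BKR,Haiman}. Its background class agrees with the half-integral $B$-field expected at an orbifold point \cite{Aspinwall}, and with the shift by $\delta_n/2$ in Beckmann's integral Mukai lattice \cite{Beckmann}.

\subsection{Applications and limitations}

Theorem \ref{main:hms} covers every dimension $2n$ and every degree $2d$. For example, it applies to smooth double EPW sextics ($n=2$, $d=1$). It also applies to the Hilbert scheme of a projective K3 surface with an ample class $mh-\delta_n$, where $h$ is primitive and $m$ is prime to $2n-2$. Theorem \ref{main:sym} applies as well to the irrational K\"ahler forms treated in \cite{SS}.

In all these cases the closed-open map is an isomorphism from quantum cohomology to Hochschild cohomology. The proof also gives split-generators: if branes $L_1,\dots,L_r$ split-generate $\F(S)$, then the objects $\Phi_n(L_{i_1}\otimes\dots\otimes L_{i_n})$ split-generate $\F(X_n)$.

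We prove nothing about the zero background class on $X_n$ for $n\geq 2$, about polarizations of higher divisibility, or about other deformation types of hyperk\"ahler manifolds.

\section{The Fukaya category}
\label{sec:fuk}

The symplectic manifolds in this section are closed and connected, with $c_1=0$ and a background class. We need only products of the manifolds $X_k$ and their opposites. The opposite $X^-$ has the negated symplectic form and the same background class. The background class of a product is the sum of those of the factors.

\subsection{Branes}
\label{subsec:branes}

The category $\F(X)$ is a $\Z$-graded, proper, cohomologically unital $A_\infty$ category over $\Lambda$. Its objects are called \emph{branes}. They are closed immersed Lagrangians with a grading, a relative spin structure for $b_X$, and a bounding cochain with coefficients in $\Lambda_+$. Intersections of immersed Lagrangians are understood as fibre products. We require the following.
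\begin{enumerate}
\item Moving a brane by a Hamiltonian diffeomorphism does not change its quasi-isomorphism class.
\item Let $L$ be an embedded Lagrangian with a grading and a relative spin structure. Suppose that, for some tame almost complex structure, all holomorphic spheres in $X$ and all holomorphic discs on $L$ are constant. Then $L$ admits a bounding cochain.
\item $\F(X^-)\simeq\F(X)^{op}$.
\item There is a quasi-isomorphism of bimodules
\[ hom(K,L)^\vee\simeq hom(L,K)[m],\qquad m=\tfrac12\dim_\R X. \]
\end{enumerate}
We refer to (4) as Serre duality. It is the weak proper Calabi--Yau structure of \cite[\S2.5]{PS}.

\subsection{The energy filtration}
\label{subsec:energy}

If $L_0$ and $L_1$ intersect cleanly, then $hom(L_0,L_1)$ is obtained by extension of scalars from a complex $CF(L_0,L_1)$ over $\Lambda_0$. This complex is homotopy equivalent to
\[ H^\bullet(L_0\cap L_1;\Theta)\otimes\Lambda_0, \]
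with a differential that vanishes modulo $\Lambda_+$. Here $\Theta$ is a rank one local system, and the degrees on each component are shifted by its Maslov index.

For three branes which intersect cleanly in pairs, $\mu^2$ is defined over $\Lambda_0$, and modulo $\Lambda_+$ it counts constant triangles. We need only the following case. Suppose that the components of the pairwise intersections are simply connected, that $L_0\cap L_1\cap L_2$ is finite, and that each constant triangle is regular. Let $u$ and $v$ be classes reducing to locally constant sections of $\Theta$ on $L_0\cap L_1$ and $L_1\cap L_2$. Then, for each component $Z$ of $L_0\cap L_2$,
\begin{equation}
\label{eqn:const}
\int_Z\mu^2(v,u)\equiv\sum_{p\in Z\cap L_1}\pm\,u(p)v(p)\pmod{\Lambda_+}.
\end{equation}

\begin{rmk}
The properties in \S\S\ref{subsec:branes}--\ref{subsec:energy} are part of the filtered Floer theory of \cite{FOOO,AJ,Fukaya,AFOOO}.
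\end{rmk}

\subsection{Products}
\label{subsec:kunneth}

There is a cohomologically full and faithful functor
\[ \F(X)\otimes\F(X')\to\F(X\times X'),\qquad L\otimes L'\mapsto L\times L'. \]
It is associative and compatible with permutations of the factors, up to natural quasi-isomorphism. On cleanly intersecting branes, all these maps are defined over $\Lambda_0$. Modulo $\Lambda_+$ they reduce, up to sign, to the usual cross product and its usual symmetries.

\begin{rmk}
See \cite{Amorim,Fukaya} for the filtered K\"unneth theorem.
\end{rmk}

\subsection{Correspondences}
\label{subsec:corr}

A brane $U\subset M^-\times N$ induces a functor $\D(M)\to\D(N)$, which we also denote by $U$. There is a quasi-isomorphism, natural in $K$ and $L$,
\begin{equation}
\label{eqn:rep}
hom_N(U(K),L)\simeq hom_{M^-\times N}(U,K\times L).
\end{equation}
The diagonal $\Delta_M\subset M^-\times M$ is a brane which induces the identity functor.

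Write $V^t\subset N^-\times M$ for the transpose of a second brane $V\subset M^-\times N$. Up to a fixed shift, there is a quasi-isomorphism, natural in $K$ and $K'$,
\begin{equation}
\label{eqn:comp}
hom_N(U(K),V(K'))\simeq hom_{M^-\times N\times N^-\times M}(U\times V^t,\ K\times\Delta_N\times K').
\end{equation}

\begin{rmk}
Formula \eqref{eqn:comp} is the composition theorem of quilted Floer theory. In the monotone setting this theory is due to Wehrheim and Woodward \cite{WW}. For closed symplectic manifolds in general, the correspondence functors and their composition law are constructed by Fukaya \cite{Fukaya}. We do not require \eqref{eqn:rep} or \eqref{eqn:comp} to be defined over $\Lambda_0$.
\end{rmk}

\subsection{Automatic split-generation}
\label{subsec:auto}

We assume the following statement.

\begin{thm}[Ganatra \cite{Ganatra}, Sanda \cite{Sanda}]
\label{thm:auto}
The category $\F(X)$ is non-degenerate if and only if $\D(X)$ has a non-zero homologically smooth full subcategory. In that case every such subcategory split-generates, and the closed-open map $\QH^\bullet(X)\to\HH^\bullet(\F(X))$ is an isomorphism.
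\end{thm}

Combining this with \S\ref{subsec:kunneth}, we see that if $\F(X)$ and $\F(X')$ are non-degenerate, then $\F(X\times X')$ is non-degenerate and is split-generated by products. We then identify $\D(X\times X')$ with the split-closed tensor product $\D(X)\otimes\D(X')$.

\begin{rmk}
Theorem \ref{thm:auto} is a formal consequence of properties of the open-closed map, which is constructed for closed symplectic manifolds in \cite{AFOOO}. Some references in this section use $\Z/2$-gradings, and we use the usual $\Z$-graded refinement for $c_1=0$. We do not compare the analytic models used in these references or in \cite{HK}. Theorem \ref{main:sym} holds in any model with the properties above, and Theorem \ref{main:hms} holds in any such model in which Theorem \ref{thm:hk} holds.
\end{rmk}

\section{Nested Hilbert schemes}

\subsection{Nakajima's correspondence}

Put $M_n:=S\times X_{n-1}$, with the sum of the holomorphic symplectic forms. We represent points of Hilbert schemes by ideal sheaves. Define
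\[ Q_n:=\{(x,I;J)\ :\ J\subset I,\ I/J\cong\cO_x\}\subset M_n^-\times X_n. \]
We recall the following facts \cite{ES,Lehn}, whose proofs are local on $S$. The space $Q_n$ is smooth and connected, of complex dimension $2n$. It is the blow-up of $M_n$ along the universal subscheme, and for $n\ge2$ its exceptional divisor $E$ is irreducible. The kernel of $\cO^{[n]}\to\cO^{[n-1]}$ on $Q_n$ is $\cO(-E)$. Note that $Q_1=\Delta_S$.

\begin{lem}
\label{lem:brane}
$Q_n$ is a simply connected Lagrangian submanifold, and it admits a brane structure.
\end{lem}

\begin{proof}
Over configurations of $n$ distinct points, $Q_n$ is the graph of a local isomorphism preserving the holomorphic symplectic forms. By density it is Lagrangian for the holomorphic symplectic form $\Psi$ of $M_n^-\times X_n$, and hence for $\re\Psi$. It is bimeromorphic to $M_n$, so it is simply connected and admits a grading.

The universal subscheme has codimension two and is generically smooth, and $M_n$ has trivial canonical bundle. Therefore $K_{Q_n}=\cO(E)$. The description of $\cO(-E)$ gives $[E]=\delta_n-\delta_{n-1}$ on $Q_n$. Thus $w_2(Q_n)$ is the restriction of the background class, and $Q_n$ is relatively spin.

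For unobstructedness we follow \cite{SV}. Choose a hyperk\"ahler structure $(\mathsf I,\mathsf J,\mathsf K)$ on $M_n^-\times X_n$ with $\Psi=\omega_{\mathsf J}+i\omega_{\mathsf K}$. For $|\theta|<\pi/2$, the complex structure $\mathsf J_\theta=\cos\theta\,\mathsf J+\sin\theta\,\mathsf K$ is tamed by $\re\Psi$. On a $\mathsf J_\theta$-holomorphic curve, the real part of $e^{-i\theta}\Psi$ is the area form and the imaginary part vanishes. So a non-constant holomorphic sphere, or disc on $Q_n$, has $\Psi$-period in $e^{i\theta}\R_{>0}$. The periods of $\Psi$ on $H_2(M_n^-\times X_n,Q_n;\Z)$ form a countable set. Hence there are no such curves for general $\theta$, and \S\ref{subsec:branes}(2) applies.
\end{proof}

We fix brane structures on the $Q_n$, choosing that of the diagonal for $n=1$.

\subsection{Squares of ideals}

From here until the end of \S\ref{sec:heis}, fix $n\ge2$ and abbreviate
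\[ M:=M_n,\qquad N:=X_n,\qquad P:=S\times S\times X_{n-2},\qquad Q:=Q_n. \]
The first three are complex manifolds of dimension $2n$. Let $\sigma$ exchange the first two factors of $P$. Define two branes in $M^-\times P$:
\[ R:=\Delta_S\times Q_{n-1}^t=\{(x,I;\,x,y,I'')\ :\ I\subset I'',\ I''/I\cong\cO_y\},\qquad R':=\sigma(R). \]

Let $G$ be the complex space parametrizing flat families of points $x,x'\in S$ and ideals
\[ J\subset I\subset I'',\qquad J\subset I'\subset I'', \]
where $J$ has colength $n$ and
\[ I/J\cong\cO_x,\qquad I''/I'\cong\cO_x,\qquad I'/J\cong\cO_{x'},\qquad I''/I\cong\cO_{x'}. \]
In a family, these conditions mean that each quotient is a line bundle on the graph of the indicated section. There is a map
\[ G\to M\times M,\qquad (x,x',J,I,I',I'')\mapsto\big((x,I),(x',I')\big). \]
Unwinding the definitions gives an equality of complex spaces
\begin{equation}
\label{eqn:G}
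G=(Q\times Q^t\times\Delta_P)\cap(R\times R'^{\,t}\times\Delta_N)
\end{equation}
inside $M\times M\times N\times N\times P\times P$, with the factors suitably ordered.

The smoothness in the next lemma is due to Negu\c{t} \cite{Negut}. We include a proof because the scheme structure matters.

\begin{lem}
\label{lem:G}
$G$ is smooth, connected and simply connected, of complex dimension $2n$. In particular, the intersection \eqref{eqn:G} is clean.
\end{lem}

\begin{proof}
Put $F:=I''/J$, a sheaf of length two. A point of $G$ consists of a surjection $\varphi\colon I''\to F$ together with two subsheaves $\ell=I/J$ and $\ell'=I'/J$ of $F$, of length one, subject to the conditions on supports.

We first show that the deformations of $(F,\ell,\ell')$ are unobstructed. In local coordinates on $S$, the sheaf $F$ is given by two commuting $2\times2$ matrices. Choose a basis whose first vector spans $\ell$, so that the matrices are
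\[ \begin{pmatrix}x_i&t_i\\0&x_i'\end{pmatrix},\qquad i=1,2. \]
The subsheaf $\ell'$ is a point $[u:v]\in\mathbb P^1$ satisfying
\[ (x_i-x_i')u+t_iv=0,\qquad i=1,2. \]
These two equations imply that the matrices commute. They also imply that $F/\ell'$ is supported at $x$, as one sees by taking traces. They cut out a vector bundle over $\mathbb P^1$, which is smooth.

Next we show that, across a small extension of Artin rings, the pair $(I'',\varphi)$ can be lifted over any given lift of $F$. The ideal $I''$ lifts because $X_{n-2}$ is smooth. The obstruction to lifting $\varphi$ lies in $\Ext^1(I'',F)$. Changing the lift of $I''$ changes this obstruction by an arbitrary element of the image of
\[ \varphi_*\colon\Ext^1(I'',I'')\to\Ext^1(I'',F). \]
The Serre dual of $\varphi_*$ is $\varphi^*\colon\Ext^1(F,I'')\to\Ext^1(I'',I'')$, whose kernel is the cokernel of
\[ \Hom(I'',I'')\to\Hom(J,I''). \]
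Every homomorphism between ideals of finite colength extends to an endomorphism of $\cO_S$, so is a scalar. Hence this cokernel is zero, and $\varphi_*$ is surjective. This proves that $G$ is smooth.

The space of flags $J\subset I\subset I''$ is connected, since it is obtained from $X_{n-2}$ by twice taking a product with $S$ and projectivizing a family of ideals. The space $G$ maps properly onto it. The fibre is $\mathbb P^1$ if $F\cong\cO_x^{\oplus2}$, and a point otherwise. Thus $G$ is connected. Finally, the map $G\to P$ recording $(x,x',I'')$ is an isomorphism over configurations of distinct points. So $G$ is bimeromorphic to $P$, and is simply connected of dimension $2n$.
\end{proof}

\subsection{General position}

A point $(x,I)\in M$ determines a zero-cycle $x+[I]$ of degree $n$ on $S$. Consider the pairs $((x,I),(x',I'))$ for which the two cycles are equal and consist of $n$ distinct points. These pairs form two disjoint Lagrangian submanifolds of $M^-\times M$: the locus $\Gamma_0$ where $x=x'$, and the locus $\Gamma_1$ where $x\ne x'$. The first is an open subset of $\Delta_M$.

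\begin{lem}
\label{lem:generic}
There is a closed analytic subset $\Sigma\subset M\times M$, of complex dimension less than $2n$, over whose complement the following hold.
\begin{enumerate}
\item The fibre product $Q\times_NQ$ is transverse, and maps isomorphically to $\Gamma_0\sqcup\Gamma_1$.
\item The fibre product $R\times_PR'$ is transverse, and maps isomorphically to $\Gamma_1$.
\item $\Delta_M$ and $Q$ map isomorphically to $\Gamma_0$, where $Q$ maps through the diagonal.
\item $G$ maps isomorphically to $\Gamma_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ consist of the points of $\Delta_M$, and of the image of $G$, whose cycle has a repeated point. Both $\Delta_M$ and $G$ are irreducible of dimension $2n$, so $\dim\Sigma<2n$.

Consider a point of either fibre product, lying over $((x,I),(x',I'))$. If $I=I'$, then $x=x'$ and the pair lies in $\Delta_M$. If $I\ne I'$, then $J=I\cap I'$ and $I''=I+I'$ define a point of $G$ over the pair. So away from $\Sigma$ only configurations of distinct points occur. Over such configurations, all projections from $Q$, $R$ and $R'$ to their factors are local isomorphisms, and the assertions follow by listing the points.
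\end{proof}

\section{The Heisenberg relation}
\label{sec:heis}

\subsection{Statement}

This section does not assume non-degeneracy.

\begin{thm}
\label{thm:heis}
There are integers $a,b$ and a quasi-isomorphism of $\F(M)$-bimodules
\[ hom_M(K,K')[a]\ \oplus\ hom_P(R(K),R'(K'))[b]\ \simeq\ hom_N(Q(K),Q(K')). \]
\end{thm}

When $\F(S)$ is non-degenerate, we shall see in \S\ref{subsec:monad} that $a=b=0$.

\subsection{Construction of the map}

Put $W:=M^-\times M$ and $T:=K\times K'\subset W$. For a symplectic manifold $Z$ and a brane $U\subset W\times Z\times Z^-$, define an $\F(M)$-bimodule
\[ \B_U(K,K'):=hom(U,\ T\times\Delta_Z). \]
We use three such branes:
\[
\begin{array}{lll}
A:=Q\times Q^t, &\text{with } Z=N;\\[2pt]
B_0:=\Delta_M, &\text{with } Z=P_0:=\pt;\\[2pt]
B_1:=R\times R'^{\,t}, &\text{with } Z=P_1:=P.
\end{array}
\]
By \S\ref{subsec:corr}, the bimodules $\B_{B_0}$, $\B_{B_1}$ and $\B_A$ are, up to shifts, the three bimodules in the theorem. We shall construct homogeneous maps $f_i\colon\B_{B_i}\to\B_A$ whose sum is a quasi-isomorphism.

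Fix $i\in\{0,1\}$. In the manifold
\[ W_i:=W\times(N\times N^-)\times(P_i\times P_i^-) \]
consider the three branes
\[ \widehat A:=A\times\Delta_{P_i},\qquad \widehat B:=B_i\times\Delta_N,\qquad \widehat T:=T\times\Delta_N\times\Delta_{P_i}. \]
The intersection $G_i:=\widehat A\cap\widehat B$ is $Q$ for $i=0$, and is $G$ for $i=1$. In both cases it is clean, connected and simply connected, by Lemmas \ref{lem:brane} and \ref{lem:G}. Its local system $\Theta$ is therefore trivial, and $H^1(G_i)=0$. The differential in \S\ref{subsec:energy} has degree one, so it kills $H^0(G_i)\otimes\Lambda_0$. We obtain a homogeneous cocycle
\[ \alpha_i\in CF(\widehat A,\widehat B) \]
which reduces to the constant function $1$ on $G_i$.

The manifolds $N$ and $P_i$ have no odd cohomology \cite{Goettsche}. Hence, for $Z=N$ or $P_i$, the complex $CF(\Delta_Z,\Delta_Z)$ is homotopy equivalent to $H^\bullet(Z)\otimes\Lambda_0$ with zero differential. Using \S\ref{subsec:kunneth}, define $f_i$ as the composite
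\[
\B_{B_i}\xrightarrow{\ \otimes1\ }\B_{B_i}\otimes H^\bullet(N)\simeq hom(\widehat B,\widehat T)
\xrightarrow{\ \mu^2(-,\alpha_i)\ }hom(\widehat A,\widehat T)\simeq\B_A\otimes H^\bullet(P_i)\xrightarrow{\ \int_{P_i}\ }\B_A .
\]
The middle arrow is the map of Yoneda modules induced by $\alpha_i$, pulled back along the functor $(K,K')\mapsto\widehat T$. So every arrow is a morphism of bimodules.

\subsection{Proof of Theorem \ref{thm:heis}}

We must show that $f_0\oplus f_1$ is a quasi-isomorphism for each pair $(K,K')$. By naturality and \S\ref{subsec:branes}(1), we may first move $K$ and $K'$ by independent Hamiltonian diffeomorphisms. These act transitively on $W$. The set $\Sigma$ has real codimension greater than $4n=\dim T$. By Sard's theorem, we may therefore assume that $T$ misses $\Sigma$ and is transverse to $\Gamma_0$ and $\Gamma_1$. Put
\[ \mathcal X_i:=T\cap\Gamma_i . \]
These are finite sets.

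By Lemma \ref{lem:generic}, the intersections defining our three complexes are transverse. Their models over $\Lambda_0$ are free modules, with bases as follows:
\[ \B_{B_0}:\ \mathcal X_0,\qquad \B_{B_1}:\ \mathcal X_1,\qquad \B_A:\ \mathcal X_0\sqcup\mathcal X_1 . \]
Their differentials vanish modulo $\Lambda_+$, and the maps $f_i$ are defined over $\Lambda_0$. We compute $f_i$ modulo $\Lambda_+$.

The intersection $\widehat B\cap\widehat T$ is clean, with one copy of $N$ for each element of $\mathcal X_i$. The intersection $\widehat A\cap\widehat T$ is clean, with one copy of $P_i$ for each element of $\mathcal X_0\sqcup\mathcal X_1$. A point of the triple intersection is a point of $G_i$ lying over $T$. By Lemma \ref{lem:generic}(3) and (4), there is exactly one such point $p_\xi$ for each $\xi\in\mathcal X_i$. It lies on the copy of $N$ and on the copy of $P_i$ labelled by $\xi$.

The three tangent spaces at $p_\xi$ intersect trivially, because $G_i$ projects isomorphically to $\Gamma_i$ near $p_\xi$, and $\Gamma_i$ is transverse to $T$. Moreover, the real dimensions of the pairwise intersections add up to
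\[ \dim G_i+\dim N+\dim P_i=\tfrac12\dim W_i . \]
By Lemma \ref{lem:triangle}, the constant triangle at $p_\xi$ is regular.

Now start with the generator $\xi\in\mathcal X_i$ of $\B_{B_i}$. Modulo $\Lambda_+$, its image in $hom(\widehat B,\widehat T)$ is the function equal to $\pm1$ on the copy of $N$ labelled by $\xi$, and zero elsewhere. By \eqref{eqn:const}, its product with $\alpha_i$ has integral $\pm1$ on the copy of $P_i$ labelled by $\xi$, and integral zero on every other copy. Thus
\[ f_i(\xi)\equiv\pm\,\xi\pmod{\Lambda_+}. \]
So $f_0\oplus f_1$ is a chain map between finite free $\Lambda_0$-modules which is invertible modulo the maximal ideal. It is therefore an isomorphism of complexes. \qed

\section{Split-generation}

In this section we assume that $\F(S)$ is non-degenerate, and write $\cC:=\D(S)$. By Theorem \ref{thm:auto}, $\cC$ is smooth and proper, and $\HH^\bullet(\cC)\cong H^\bullet(S;\Lambda)$.

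A functor $F$ from a smooth and proper category to a proper one has a right adjoint $F^\dagger$. If both categories satisfy Serre duality with the same shift, then $F^\dagger$ is also left adjoint to $F$. This applies to all the functors below.

\subsection{Permutation functors}

The endofunctors of $\cC^{\otimes n}$ are its perfect bimodules. They form an idempotent complete category with finite-dimensional morphism spaces, so the Krull--Schmidt theorem holds for them. We write $w$ for the endofunctor given by a permutation $w\in\fS_n$.

\begin{lem}
\label{lem:perm}
If $w^{-1}w'$ has $r$ cycles, then
\[ \Ext^\bullet(w,w')\cong H^\bullet(S;\Lambda)^{\otimes r}[-2(n-r)]. \]
In particular $\Ext^{<0}(w,w')=0$, while $\Ext^0(w,w')$ is $\Lambda$ for $w=w'$ and zero otherwise. The functors $w[k]$, for $w\in\fS_n$ and $k\in\Z$, are indecomposable and pairwise non-isomorphic.
\end{lem}

\begin{proof}
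The left side is the Hochschild cohomology of $\cC^{\otimes n}$ with coefficients in $w^{-1}w'$. By Serre duality and smoothness, it is the corresponding Hochschild homology, shifted by $2n$. This homology is a tensor product over the cycles. A cycle of any length contributes the Hochschild homology of $\cC$, since a cyclic tensor product of copies of the diagonal bimodule collapses to one copy. Converting back to cohomology shifts each of the $r$ factors by $2$. This gives the formula.

The remaining statements follow from it. In particular, the total dimension $24^r$ distinguishes $w'=w$ from $w'\ne w$.
\end{proof}

\subsection{The monad}
\label{subsec:monad}

Let $\Phi_0$ be the identity functor of $\D(\pt)$, and define
\[ \Phi_n:=Q_n\circ(\id\otimes\Phi_{n-1})\colon\ \cC^{\otimes n}\longrightarrow\D(X_n). \]
Let $c_j\in\fS_n$ move the $j$th tensor factor to the first place, keeping the other factors in order. Thus $c_1=1$. We regard $\fS_{n-1}$ as the subgroup fixing the first factor.

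\begin{prop}
\label{prop:monad}
Let $n\ge1$, and suppose that $\F(X_k)$ is non-degenerate for all $k<n$. Then
\begin{equation}
\label{eqn:mackey}
Q_n^\dagger\Phi_n\simeq\bigoplus_{j=1}^n(\id\otimes\Phi_{n-1})\,c_j,
\qquad
\Phi_n^\dagger\Phi_n\simeq\bigoplus_{w\in\fS_n}w .
\end{equation}
\end{prop}

\begin{proof}
We argue by induction, the case $n=1$ being trivial. Let $n\ge2$. The categories $\D(M)$ and $\D(P)$ are smooth, and are split-generated by products.

By \eqref{eqn:rep} and Serre duality, the transposed brane $Q_{n-1}^t$ induces a shift of $Q_{n-1}^\dagger$. Applying \eqref{eqn:rep} and \S\ref{subsec:kunneth} to products, we see that $R$ induces a shift of $\id\otimes Q_{n-1}^\dagger$, and that $R'$ induces its composite with $\sigma$. Theorem \ref{thm:heis} therefore gives an isomorphism of endofunctors of $\D(M)$,
\begin{equation}
\label{eqn:heis}
Q_n^\dagger Q_n\simeq\id[a]\ \oplus\ (\id\otimes Q_{n-1})\,\sigma\,(\id\otimes Q_{n-1}^\dagger)[b].
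\end{equation}

Compose on the right with $\id\otimes\Phi_{n-1}$, and use the first formula of \eqref{eqn:mackey} for $n-1$. The second summand becomes
\[ \bigoplus_{j=1}^{n-1}(\id\otimes Q_{n-1})\,\sigma\,(\id\otimes\id\otimes\Phi_{n-2})\,(1\times c_j)[b]. \]
Moving $\sigma$ past $\id\otimes\id\otimes\Phi_{n-2}$ turns it into the transposition $(1\,2)$, and $(1\,2)(1\times c_j)=c_{j+1}$. Hence
\[ Q_n^\dagger\Phi_n\simeq(\id\otimes\Phi_{n-1})[a]\ \oplus\ \bigoplus_{j=2}^n(\id\otimes\Phi_{n-1})\,c_j[b]. \]
Now compose on the left with $\id\otimes\Phi_{n-1}^\dagger$, and use the second formula of \eqref{eqn:mackey} for $n-1$. The $c_j$ are coset representatives for $\fS_{n-1}$, so
\[ \Phi_n^\dagger\Phi_n\simeq\bigoplus_{w\in\fS_{n-1}}w[a]\ \oplus\bigoplus_{w\notin\fS_{n-1}}w[b]. \]

The left side is isomorphic to its own adjoint, and the adjoint of $w[k]$ is $w^{-1}[-k]$. Both index sets are non-empty and closed under inversion. By Lemma \ref{lem:perm} and the Krull--Schmidt theorem, $a=-a$ and $b=-b$. So $a=b=0$, which proves both formulas.
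\end{proof}

\begin{prop}
\label{prop:crossed}
Under the same hypothesis, the full subcategory $\cA_n\subset\D(X_n)$ formed by the image of $\Phi_n$ is quasi-equivalent to a twisted crossed product $\cC^{\otimes n}\rtimes_\gamma\fS_n$, for some $\gamma\in H^2(\fS_n;\Lambda^\times)$.
\end{prop}

\begin{proof}
The category $\cA_n$ receives a functor from $\cC^{\otimes n}$, and we may take it to have the same objects. It is then determined by the monad $\Phi_n^\dagger\Phi_n$, regarded as an algebra in the monoidal $\infty$-category of $\cC^{\otimes n}$-bimodules.

The permutation action gives a monoidal functor to this $\infty$-category from the ordinary category of finite-dimensional $\fS_n$-graded vector spaces. By Lemma \ref{lem:perm}, the mapping spaces between sums of permutation functors are discrete, and this functor is fully faithful. By Proposition \ref{prop:monad}, the monad lies in its image. So the monad, with all its higher structure, comes from an ordinary graded algebra
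\[ \bigoplus_{w\in\fS_n}\Lambda e_w . \]

Since $\Phi_n^\dagger$ is both left and right adjoint to $\Phi_n$, the monad is a Frobenius algebra \cite{Lauda}. That is, it has a map to the identity functor whose composite with multiplication is a perfect pairing. By Lemma \ref{lem:perm}, this map vanishes on each $e_w$ with $w\ne1$. It follows that $e_we_{w^{-1}}\ne0$ for every $w$. Thus each $e_w$ is invertible, and the algebra is a twisted group algebra.
\end{proof}

\subsection{Proofs of Theorems \ref{main:sym} and \ref{main:hms}}
\label{subsec:pf}

\begin{proof}[Proof of Theorem \ref{main:sym}]
We use induction on $n$, so that Proposition \ref{prop:crossed} applies. The category $\cC^{\otimes n}$ is non-zero and smooth. In characteristic zero, the diagonal bimodule of a twisted crossed product by a finite group is a summand of the bimodule induced from the original diagonal. Hence $\cA_n$ is smooth. By Theorem \ref{thm:auto}, $\cA_n$ split-generates $\D(X_n)$, the category $\F(X_n)$ is non-degenerate, and
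\begin{equation}
\label{eqn:hh2}
\HH^2(\cC^{\otimes n}\rtimes_\gamma\fS_n)\cong H^2(X_n;\Lambda).
\end{equation}

It remains to show that $\gamma$ is trivial. By Schur's theorem, $H^2(\fS_n;\Lambda^\times)$ is zero for $n\le3$ and is $\Z/2$ for $n\ge4$. In the non-trivial twisted group algebra, $e_{(1\,2)}$ and $e_{(3\,4)}$ anticommute.

Suppose then that $n\ge4$ and that $\gamma$ is non-trivial. The left side of \eqref{eqn:hh2} is
\[ \Big(\bigoplus_{w\in\fS_n}\Ext^2(\id,w)\Big)^{\fS_n}. \]
Here an element $g$ commuting with $w$ acts on the summand indexed by $w$ through its natural action, multiplied by the commutator of $e_g$ and $e_w$. By Lemma \ref{lem:perm}, only the identity and the transpositions contribute.

The identity contributes $(H^2(S;\Lambda)^{\oplus n})^{\fS_n}$, of dimension $22$. The summand indexed by $(1\,2)$ is the line $H^0(S;\Lambda)^{\otimes(n-1)}$. The natural action of $(3\,4)$ on this line exchanges two unit classes, and so is trivial. Its twisted action is therefore $-1$, and the transpositions contribute no invariants. The left side of \eqref{eqn:hh2} thus has dimension $22$, whereas $b_2(X_n)=23$. This contradiction shows that $\gamma$ is trivial, and hence that $\D(X_n)\simeq\Sym^n\cC$.

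Finally, suppose that $\D(S)\simeq D^bCoh(Y)$ for a K3 surface $Y$ over $\Lambda$. This category is smooth, so $\F(S)$ is non-degenerate by Theorem \ref{thm:auto}. Its $n$th symmetric power is the derived category of $\fS_n$-equivariant coherent sheaves on $Y^n$. By \cite{BKR,Haiman}, this is equivalent, through a Fourier--Mukai functor, to $D^bCoh(Y^{[n]})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:hms}]
Take a K3 surface with a Ricci-flat K\"ahler form $\omega$ in a primitive integral class of square $2d$. Rotate its complex structure so that $\omega=\re\Omega$, and call the result $S$. By Theorems \ref{thm:hk} and \ref{main:sym}, $(X_n,\omega_n)$ is homologically mirror to $Y_d^{[n]}$.

Now give $X_n$ a rotated complex structure for which $\omega_n$ is K\"ahler. It becomes a projective manifold of $\mathrm{K3}^{[n]}$ type, polarized by $[\omega_n]$. This class has square $2d$. It has divisibility one, because it is primitive in the unimodular summand $H^2(S;\Z)$.

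The moduli space of polarized manifolds of $\mathrm{K3}^{[n]}$ type, with a given square and divisibility one, is connected \cite{Apostolov}. So $(X,H)$ and $(X_n,[\omega_n])$ are joined by a chain of polarized families. Moser's argument gives a symplectomorphism between them which induces parallel transport on cohomology. Parallel transport preserves the Beauville--Bogomolov form, and hence the canonical background class. The theorem follows.
\end{proof}

\appendix

\section{Constant triangles}

\begin{lem}
\label{lem:triangle}
Let $L_0,L_1,L_2$ be Lagrangians in $X$ which pass through a point $p$ and intersect cleanly in pairs. Write $\lambda_i:=T_pL_i$ and $U_{ij}:=\lambda_i\cap\lambda_j$. Suppose that
\[ \lambda_0\cap\lambda_1\cap\lambda_2=0,\qquad \dim U_{01}+\dim U_{12}+\dim U_{02}=\tfrac12\dim X. \]
Then, for every tame almost complex structure, the linearized operator of the constant triangle at $p$ is invertible. Here the limits at the three corners are allowed to vary in the pairwise intersections.
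\end{lem}

\begin{proof}
An element of the kernel is a finite-energy holomorphic map to $T_pX$, with boundary on the linear subspaces $\lambda_i$. By Stokes' theorem it has zero area. It is therefore constant, with value in $\lambda_0\cap\lambda_1\cap\lambda_2=0$. So it suffices to show that the index is zero, and for this we may choose the complex structure on $T_pX$ freely.

Any two of the $U_{ij}$ lie in a common Lagrangian subspace, so they are symplectically orthogonal. Their sum is direct: if $u_{01}+u_{12}+u_{02}=0$, then each term lies in all three $\lambda_i$. By the dimension hypothesis, $U:=U_{01}\oplus U_{12}\oplus U_{02}$ is Lagrangian.

We have $U\cap\lambda_0=U_{01}\oplus U_{02}$. Choose a complement $V_{12}$ to this subspace in $\lambda_0$. It is orthogonal to $U_{01}$ and $U_{02}$, and it pairs perfectly with $U_{12}$. Choose $V_{02}\subset\lambda_1$ and $V_{01}\subset\lambda_2$ in the same way.

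Shear $V_{12}$ inside $\lambda_0$, by a linear map to $U_{01}\oplus U_{02}$, so that it becomes orthogonal to $V_{01}$ and $V_{02}$. Then shear $V_{02}$ inside $\lambda_1$, by a linear map to $U_{01}$, so that it becomes orthogonal to $V_{01}$. The second step preserves orthogonality to $V_{12}$. We obtain a symplectic direct sum
\[ T_pX=\bigoplus_{i<j}(U_{ij}\oplus V_{ij}). \]
The subspaces $\lambda_i$ and $\lambda_j$ both meet the summand indexed by $ij$ in $U_{ij}$, and the third Lagrangian meets it in $V_{ij}$.

For a complex structure respecting this decomposition, the operator splits into three summands. In each summand, the puncture between the two equal boundary conditions is removable. What remains is the Cauchy--Riemann operator on a strip with constant, transverse boundary conditions, which has index zero.
\end{proof}

\begin{thebibliography}{GHHPS}

\bibitem[AFOOO]{AFOOO} M.~Abouzaid, K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Quantum cohomology and split generation in Lagrangian Floer theory}, arXiv:2606.12257.

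\bibitem[AS]{AS} M.~Abouzaid and I.~Smith, \emph{Homological mirror symmetry for the 4-torus}, Duke Math. J. 152 (2010).

\bibitem[AJ]{AJ} M.~Akaho and D.~Joyce, \emph{Immersed Lagrangian Floer theory}, J. Differential Geom. 86 (2010).

\bibitem[Am]{Amorim} L.~Amorim, \emph{The K\"unneth theorem for the Fukaya algebra of a product of Lagrangians}, Internat. J. Math. 28 (2017).

\bibitem[Ap]{Apostolov} A.~Apostolov, \emph{Moduli spaces of polarized irreducible symplectic manifolds are not necessarily connected}, Ann. Inst. Fourier 64 (2014).

\bibitem[Asp]{Aspinwall} P.~Aspinwall, \emph{Enhanced gauge symmetries and K3 surfaces}, Phys. Lett. B 357 (1995).

\bibitem[BH]{BH} S.~Bai and S.~Haney, \emph{On intrinsic homological mirror symmetry for toric degenerations}, arXiv:2609.21720.

\bibitem[Bea]{Beauville} A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

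\bibitem[Bec]{Beckmann} T.~Beckmann, \emph{Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure}, Compos. Math. 159 (2023).

\bibitem[BKR]{BKR} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).

\bibitem[CL]{CL} S.~Cautis and A.~Licata, \emph{Heisenberg categorification and Hilbert schemes}, Duke Math. J. 161 (2012).

\bibitem[ES]{ES} G.~Ellingsrud and S.~A.~Str{\o}mme, \emph{An intersection number for the punctual Hilbert scheme of a surface}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[Fuk]{Fukaya} K.~Fukaya, \emph{Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor}, SIGMA 21 (2025), 031.

\bibitem[FOOO]{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, Amer. Math. Soc., 2009.

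\bibitem[Gan]{Ganatra} S.~Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.

\bibitem[GHHPS]{GHHPS} S.~Ganatra, A.~Hanlon, J.~Hicks, D.~Pomerleano and N.~Sheridan, \emph{Homological mirror symmetry for Batyrev mirror pairs}, arXiv:2406.05272.

\bibitem[G\"o]{Goettsche} L.~G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. 286 (1990).

\bibitem[Gro]{Grojnowski} I.~Grojnowski, \emph{Instantons and affine algebras I: the Hilbert scheme and vertex operators}, Math. Res. Lett. 3 (1996).

\bibitem[HK]{HK} P.~Hacking and A.~Keating, \emph{Homological mirror symmetry for projective K3 surfaces}, preprint, 2025.

\bibitem[Hai]{Haiman} M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).

\bibitem[Kru]{Krug} A.~Krug, \emph{Symmetric quotient stacks and Heisenberg actions}, Math. Z. 288 (2018).

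\bibitem[Lau]{Lauda} A.~Lauda, \emph{Frobenius algebras and ambidextrous adjunctions}, Theory Appl. Categ. 16 (2006).

\bibitem[Leh]{Lehn} M.~Lehn, \emph{Chern classes of tautological sheaves on Hilbert schemes of points on surfaces}, Invent. Math. 136 (1999).

\bibitem[MS]{MS} C.~Y.~Mak and I.~Smith, \emph{Fukaya--Seidel categories of Hilbert schemes and parabolic category $\mathcal O$}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Nak]{Nakajima} H.~Nakajima, \emph{Heisenberg algebra and Hilbert schemes of points on projective surfaces}, Ann. of Math. 145 (1997).

\bibitem[Neg]{Negut} A.~Negu\c{t}, \emph{Hecke correspondences for smooth moduli spaces of sheaves}, Publ. Math. IH\'ES 135 (2022).

\bibitem[PS]{PS} T.~Perutz and N.~Sheridan, \emph{Automatic split-generation for the Fukaya category}, arXiv:1510.03848.

\bibitem[San]{Sanda} F.~Sanda, \emph{Computation of quantum cohomology from Fukaya categories}, Int. Math. Res. Not. (2021).

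\bibitem[Sei]{Seidel} P.~Seidel, \emph{Homological mirror symmetry for the quartic surface}, Mem. Amer. Math. Soc. 236 (2015).

\bibitem[She]{Sheridan} N.~Sheridan, \emph{Homological mirror symmetry for Calabi--Yau hypersurfaces in projective space}, Invent. Math. 199 (2015).

\bibitem[SS]{SS} N.~Sheridan and I.~Smith, \emph{Homological mirror symmetry for generalized Greene--Plesser mirrors}, Invent. Math. 224 (2021).

\bibitem[SV]{SV} J.~Solomon and M.~Verbitsky, \emph{Locality in the Fukaya category of a hyperk\"ahler manifold}, Compos. Math. 155 (2019).

\bibitem[WW]{WW} K.~Wehrheim and C.~Woodward, \emph{Quilted Floer cohomology}, Geom. Topol. 14 (2010).

\end{thebibliography}

\end{document}
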